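\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\DD}{\mathsf D}
\newcommand{\td}{\widetilde}

\begin{document}

\title[No uniform spectral gap]{No uniform spectral gap for three-manifolds of infinite volume with negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct negatively curved asymptotically hyperbolic three-manifolds on which Laplacians twisted by flat unitary bundles have scattering resonances converging to the real axis at a prescribed polynomial rate. On finite covers of the same manifolds, the cutoff resolvent of the scalar Laplacian exceeds a prescribed power of the frequency. Hence the spectral gap theorem for surfaces has no three-dimensional version which is uniform in bundles or covers. The bundles are designed to refocus a wave after it has equidistributed on a closed totally geodesic surface.
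\end{abstract}

\maketitle

\section{Introduction}

Bourgain--Dyatlov \cite{BD} proved that every convex cocompact hyperbolic surface has an essential spectral gap. Tao \cite{Tao}, using the work of Vacossin \cite{Vac}, extended this to asymptotically hyperbolic surfaces of variable negative curvature. On such a surface a strip below the real axis is free of high frequency resonances, and the cutoff resolvent is $O(\lambda^{-1}\log\lambda)$ for large real $\lambda$. Zworski \cite[Conjecture 3]{Zw} predicts a gap for every hyperbolic trapped set, and \cite{Tao} points to variable curvature in higher dimensions as the next case. The main tools of the subject, local microlocal estimates and the fractal uncertainty principle, apply unchanged to vector valued functions. One therefore expects a proof of a gap to work uniformly for all finite covers and all flat unitary bundles. We show that in dimension three this uniform statement is false.

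Let $X$ be a Riemannian three-manifold obtained from a convex cocompact hyperbolic manifold by changing the metric on a compact set. In particular $X$ is even asymptotically hyperbolic. For a flat unitary bundle $E\to X$, let $\Delta_E\geq0$ be the Laplacian on its sections. The resolvent
\[
R_E(\lambda)=(\Delta_E-1-\lambda^2)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}
\]
continues meromorphically from $\Im\lambda>1$ to $\CC$, and its poles are the \emph{resonances of $E$}. We write $R_{X''}$ for the scalar resolvent on a finite cover $X''\to X$.

\begin{thm*}
For every $N\geq1$ there are a smooth three-manifold $X$ as above with strictly negative sectional curvature, a function $\chi\in C_c^\infty(X)$ and $\lambda_0>0$ such that the following hold for every real $\lambda\geq\lambda_0$.
\begin{enumerate}
\item Some flat unitary bundle over $X$ of rank at most $\lambda^7$ has a resonance $\zeta$ with
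\[
|\zeta-\lambda|\leq\lambda^{-N}.
\]
\item Some finite cover $X''\to X$ satisfies, with $\chi$ pulled back to $X''$,
\[
\|\chi R_{X''}(\lambda)\chi\|_{L^2\to L^2}\geq\lambda^{N}.
\]
\end{enumerate}
\end{thm*}

Since the curvature is negative, the trapped set of $X$ is uniformly hyperbolic. The metric can be taken arbitrarily $C^1$-close to a hyperbolic one. The Theorem does not decide whether the scalar Laplacian on $X$ itself has a gap. It shows that a proof of this would have to distinguish the trivial bundle from other flat bundles. In (2) we do not control the degree of the cover, and we make no claim about its resonances.

The manifold contains a closed totally geodesic surface $\Sigma$ which repels geodesics very slowly, and a handle joining its two sides. A beam leaving the handle at a nearly critical angle stays close to $\Sigma$ for a large multiple of $\log\lambda$, and equidistributes there. We want it to refocus into the other end of the handle. The Gram kernels $G_-$ of the spreading wave and $G_+$ of the focusing wave agree at intermediate times with a homogeneous kernel $G_0$. Thus $G_++G_--G_0$ solves the equation and has the desired behaviour at both ends. The main point is that it is positive, up to a small error, over each pair of pants in $\Sigma$. It is then the Gram kernel of a vector valued solution over each piece. The solutions differ on overlaps by constant unitary matrices, and these define the bundle. The rank is bounded by a power of $\lambda$ independent of the accuracy, which lets us pass from quasimodes to resonances as in Tang--Zworski \cite{TZ} and Stefanov \cite{St}.

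Gaps under the pressure condition are due to Ikawa \cite{Ik} and Nonnenmacher--Zworski \cite{NZ}. Dyatlov--Zahl \cite{DZa} introduced the fractal uncertainty principle to go beyond that condition; see \cite{CD} for recent progress on surfaces. In higher dimensions, Cohen's theorem \cite{Co} gives a gap for real and complex hyperbolic manifolds whose limit sets contain no round, respectively complex, circles \cite{Tao,Cu}. Gaps which are uniform in families of covers of surfaces were obtained in \cite{OW,Na,CMN}. Fu--Gong--Wang \cite{FGW} proved that the control estimate of Dyatlov--Jin \cite{DJ} on closed hyperbolic surfaces is uniform over all flat unitary bundles. Our construction has two antecedents. Faure--Nonnenmacher--De Bi\`evre \cite{FND} built scars from revivals of quantum cat maps, and Ganguly--Srivastava \cite{GS} and Alon--Ganguly--Srivastava \cite{AGS} built localized eigenvectors on graphs by gluing trees along their leaves. Matching two functions through their Gram operators is an idea of Uhlmann \cite{Uh}, and the passage to finite covers follows Lubotzky--Shalom \cite{LS}.

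\section{Geometric preliminaries}

We fix a large integer $M$, to be chosen in terms of $N$ in \S\ref{s:proof}. We take $\lambda$ large and put
\[
h=\lambda^{-1},\qquad P=\Delta-1-\lambda^2.
\]
Constants in $\lesssim$ may depend on $M$, on the manifold and on the number of derivatives taken. In contrast, \emph{the exponent in $\lambda^{O(1)}$ is always bounded by an absolute constant}. A function is \emph{negligible} if it is $O(\lambda^{-\infty})$ with all derivatives.

\subsection{The manifold}\label{s:manifold}
Let $\Sigma=\Gamma\backslash\HH^2$ be the double of the hyperbolic pair of pants whose three boundary geodesics have length $\ell=120M$. Denote its halves by $V_1,V_2$ and its area by $|\Sigma|$. Fix $o$ in the interior of $V_1$. Choose $\delta\in(0,1)$ so that the $\delta$-neighbourhoods of the three geodesics are disjoint embedded annuli, and $B(o,2\delta)$ is an embedded disc which misses them. We also write $o$ for a lift to $\HH^2$, and put $\Ocal=\Gamma o$.

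Given a small $\mu>0$, choose a smooth even function $\varphi$ with
\[
\varphi''>0,\qquad \varphi''(0)=\mu^2,\qquad \varphi(r)=\cosh r\ \text{ for }|r|\geq1,\qquad \|\varphi-\cosh\|_{C^1}\leq\tfrac12 .
\]
To get $\varphi''$, add to $\cosh$ an even function supported in $(-1,1)$ with integral zero and small $L^1$ norm. The $C^1$ distance can be made as small as we wish. The metric
\[
dr^2+\varphi(r)^2g_\Sigma\quad\text{on }\RR\times\Sigma
\]
has sectional curvatures between $-\varphi''/\varphi$ and $-(1+\varphi'^2)/\varphi^2$. It is negatively curved, and it is hyperbolic for $|r|\geq1$.

Let $R$ be large, depending only on $\delta$. In $\RR\times\HH^2$ let $z_\pm=(\pm R,o)$, and let $\Pi_\pm$ be the totally geodesic plane through $z_\pm$ orthogonal to the axis $\RR\times\{o\}$. It bounds a half-space $H_\pm\subset\{\pm r\geq R\}$. The unit neighbourhood of $H_\pm$ lies over $B(o,\delta)$, so it embeds in $\RR\times\Sigma$. We define $X$ by removing $H_\pm$ from $\RR\times\Sigma$ and gluing $\Pi_-$ to $\Pi_+$ by $(r,x)\mapsto(-r,x)$. If $\iota$ is the reflection in $\Pi_+$, the gluing extends to the isometry
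\[
\tau(r,x)=\iota(-r,x)
\]
between neighbourhoods of the two planes. For $\varphi=\cosh$ this is Klein's combination, and it gives a convex cocompact hyperbolic manifold with group $\Gamma*\mathbb Z$. Thus $X$ is of the type considered in the Theorem.

\subsection{Two counting lemmas}
Let $\td V\subset\HH^2$ be a component of the preimage of $V_1$ or $V_2$. It is convex, and its stabilizer $A\subset\Gamma$ is free of rank two. Put $\varrho(x)=d(x,\td V)$.

\begin{lem}\label{l:pants}
We have
\begin{align}
\sum_{a\in A}e^{-d(x,ay)/4}&\lesssim e^{(\varrho(x)+\varrho(y))/4},\label{e:poinc1}\\
\sum_{a\in A}e^{-d(x,ay)/2}&\lesssim e^{-\varrho(y)/2}\qquad\text{if }\varrho(x)\leq1.\label{e:poinc2}
\end{align}
Moreover, $A$ has a normal subgroup $A'$ of index at most $\lambda$ with the following property. If $x,x'$ are within distance $1$ of a boundary line of $\td V$ with stabilizer $\langle c\rangle$, then
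\begin{equation}\label{e:girth}
\sum_{a\in A'\setminus\langle c\rangle}e^{-d(x,ax')/2}\lesssim\lambda^{-M}.
\end{equation}
\end{lem}

\begin{proof}
The three seams cut the pair of pants into two right-angled hexagons, in each of which two seams are at distance $\ell/2$. The lifted hexagons tile $\td V$ along a trivalent tree, and a geodesic segment of length $d$ in $\td V$ crosses at most $1+2d/\ell$ seams. For $x,y\in\td V$ there are therefore $O(2^{2d/\ell})=O(e^{d/10})$ elements $a$ with $d(x,ay)\leq d$. This gives \eqref{e:poinc1} by the triangle inequality. If $\bar y\in\td V$ is the point nearest to $y$ and $\varrho(x)\leq1$, then $d(x,ay)\geq\varrho(y)+d(x,a\bar y)-C$ by convexity. This gives \eqref{e:poinc2}.

For a fixed $x_0\in\td V$ and the basis of $A$ dual to two seams, the word length satisfies $|a|\leq C+2d(x_0,ax_0)/\ell$. Following Margulis \cite{Ma}, identify this basis with $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. Let $A'$ be the kernel of reduction modulo $3^{n+1}$, where $n=\lfloor\frac15\log\lambda\rfloor$. Its index is at most $3^{4n+4}\leq\lambda$. Words of length at most $n$ have entries at most $3^n$, so no nontrivial one lies in $A'$.

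By normality it suffices to prove \eqref{e:girth} for three fixed boundary lines. Let $a\in A'\setminus\langle c\rangle$ and $d=d(x,ax')$. For suitable $i,k$ the element $b=c^iac^k$ moves $x_0$ by at most $d+C$. The commutator $[b,c]$ is nontrivial, lies in $A'$, and has length at most $C+4d/\ell$. Hence $d\geq\ell(n-C)/4\geq4M\log\lambda$. Now \eqref{e:girth} follows from \eqref{e:poinc1}.
\end{proof}

The second lemma is a standard consequence of mixing, see \cite{EM}. In Fermi coordinates $(\varrho,\vartheta)$ about a geodesic line, the metric is $d\varrho^2+\cosh^2\!\varrho\,d\vartheta^2$.

\begin{lem}\label{l:equi}
There is $\kappa\in(0,1]$, depending only on $\Sigma$, with the following property. For any line, any $\varrho_0\geq1$, and any $\psi$ supported in $[\varrho_0,\varrho_0+2]\times[\vartheta_0,\vartheta_0+2]$,
\[
\Big|\sum_{y\in\Ocal}\psi(y)-\frac1{|\Sigma|}\int_{\HH^2}\psi\Big|\lesssim e^{(1-\kappa)\varrho_0}\sup\big(|\psi|+|\partial_\varrho\psi|+|\partial_\vartheta\psi|\big).
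\]
\end{lem}

\begin{proof}
Assume the supremum is $1$. Let $m_\epsilon$ be the $\Gamma$-periodization of a bump function of integral one supported in $B(o,\epsilon)$, so that $\|m_\epsilon\|_{C^1}\lesssim\epsilon^{-3}$. There are $O(e^{\varrho_0})$ points of $\Ocal$ near $\supp\psi$. Hence the sum equals $\int\psi m_\epsilon+O(\epsilon e^{\varrho_0})$.

Let $\nu(\vartheta)$ be the unit normal to the line and $\phi_t$ the geodesic flow. The curve $\nu$ is transverse to the weak stable foliation. Thicken it by $\epsilon^4$ along the weak stable leaves. This changes $m_\epsilon\circ\phi_\varrho$ by $O(\epsilon)$, and turns the integral below into a correlation of two functions on $S\Sigma$ with $C^1$ norms $O(\epsilon^{-C})$. Exponential mixing \cite{Ra} gives
\[
\int\psi(\varrho,\vartheta)\,m_\epsilon(\phi_\varrho\nu(\vartheta))\,d\vartheta=\frac1{|\Sigma|}\int\psi(\varrho,\vartheta)\,d\vartheta+O(\epsilon+\epsilon^{-C}e^{-c\varrho}).
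\]
Integrate against $\cosh\varrho\,d\varrho$ and take $\epsilon$ to be a small power of $e^{-\varrho_0}$.
\end{proof}

\subsection{Radial waves}
Let $\DD=\sqrt{\Delta_{\HH^2}-1/4}$. We call $w(\sigma)$ a \emph{pulse with delay} $t\in\RR$ if it is supported where $\sigma\asymp\lambda$ and
\[
|\partial_\sigma^j(e^{it\sigma}w(\sigma))|\lesssim\lambda^{-j/8}\quad\text{for all }j\geq0 .
\]
The kernel of $w(\DD)$ depends only on $d=d(x,y)$, and equals
\[
k(d)=\frac1{2\pi}\int w(\sigma)\Phi_\sigma(d)\,\sigma\tanh(\pi\sigma)\,d\sigma .
\]
The spherical function $\Phi_\sigma$ is real. For $\sigma\geq1$ it has the form $e^{-d/2}\sum_\pm e^{\pm i\sigma d}a_\pm(\sigma,d)$ with $|\partial_\sigma^ja_\pm|\lesssim\sigma^{-j}$ uniformly in $d$, see \cite[Appendix]{Io}. Integration by parts and elliptic regularity give, for all $j$ and $n$,
\begin{equation}\label{e:kernel}
|\nabla^jk|\lesssim\lambda^{2+j}e^{-d/2}\big(1+\lambda^{1/8}\big|d-|t|\big|\big)^{-n}.
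\end{equation}

We now separate variables on $I\times\HH^2$, where $I=[-R-1,R+1]$. Put $s=h\sigma$. The function $\varphi^{-1}v(r,\DD)f$ is annihilated by $P$ if
\begin{equation}\label{e:ode}
v''+(\lambda^2q+q_1)v=0,\qquad q=1-\frac{s^2}{\varphi^2},\quad q_1=1-\frac{\varphi''}{\varphi}-\frac1{4\varphi^2}.
\end{equation}
We work just on the transmitting side of the critical value $s=\varphi(0)$:
\[
\eta=h^{1/12},\qquad s_0=\varphi(0)\sqrt{1-\eta},\qquad \mathcal J=\{s:|s-s_0|\leq2h^{1/4}\}.
\]
Then $q\geq\eta/2$ on $I\times\mathcal J$. The function $v=p^{-1/2}\exp(i\lambda\int p\,dr)$ solves \eqref{e:ode} when
\[
p^2=q+h^2q_1+h^2p^{1/2}(p^{-1/2})''.
\]
Recursion gives a formal solution $p\sim\sum_kh^{2k}q^{1/2-3k}c_k(r,s)$, where $c_0=1$ and each $c_k$ is smooth, real and even in $r$. Since $h^2\eta^{-3}=h^{7/4}$, we can take a real, even Borel sum $p$. Then \eqref{e:ode} holds up to a negligible multiple of $v$. Define
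\[
T(r)=\int_0^r\frac{s_0\,dr'}{\varphi(r')^2\sqrt{q(r',s_0)}},\qquad T=T(R).
\]
For small $r$ we have $q(r,s_0)\leq\eta+4\mu^2r^2$. Hence $T\geq c\mu^{-1}\log\lambda-C$, where $c>0$ is absolute and $C$ is independent of $\lambda$. We fix $\mu$ so small that
\begin{equation}\label{e:T}
T\geq32L,\qquad\text{where } L:=\kappa^{-1}M\log\lambda .
\end{equation}
This completes the choice of $X$.

Let $\chi_1,\chi_2$ be cutoffs at scale $h^{1/4}$, supported in $\mathcal J$, with values in $[0,1]$. We require $\chi_1=1$ for $|s-s_0|\leq h^{1/4}/2$ and $\chi_2=1$ on $\supp\chi_1$. Let
\begin{equation}\label{e:b}
b=\chi_1\,\gamma\,\beta,\qquad \gamma(s)=e^{-(s-s_0)^2/h^{2/3}},\qquad |\beta|\asymp1,\quad|\partial_s^j\beta|\lesssim h^{-j/4}\ \text{ on }\mathcal J.
\end{equation}
The function $\beta$ is chosen in Lemma~\ref{l:beam} below. Define
\begin{gather*}
w_+(r,\sigma)=\varphi^{-1}b\,p^{-1/2}\exp\Big(i\lambda\int_R^rp\Big),\qquad w_-(r,\sigma)=\overline{w_+(-r,\sigma)},\\
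\theta(\sigma)=\chi_2\,\frac{\bar\beta}{\beta}\exp\Big(i\lambda\int_{-R}^Rp\Big).
\end{gather*}
Since $p$ is even,
\begin{equation}\label{e:allpass}
w_-=\theta w_+,\qquad|\theta|\leq1,\qquad|\theta|=1\ \text{ on }\supp b .
\end{equation}
On $\mathcal J$ the first $\sigma$-derivative of $\lambda\int_0^rp+T(r)\sigma$ is $O(h^{1/4}\eta^{-3/2})=O(h^{1/8})$. For $j\geq2$ its $j$-th derivative is $O(h^{j-1}\eta^{1/2-j})=O(h^{j/8})$. It follows that $\lambda^{-1-k}\partial_r^kw_\pm(r,\cdot)$ is a pulse with delay $T(r)\mp T$, and that $\theta$ is a pulse with delay $2T$.

For $z=(r,x)$ let $f_\pm(z;y)$ be the kernel of $w_\pm(r,\DD)$ at $(x,y)$. It satisfies \eqref{e:kernel} with $t=T(r)\mp T$ and one more power of $\lambda$, also for derivatives in $r$. The same bound holds for $P_zf_\pm$ with an additional factor $O(\lambda^{-\infty})$. Put
\[
U_\pm=f_\pm(\,\cdot\,;o),\qquad\text{so that}\qquad U_-(r,x)=\overline{U_+(-r,x)} .
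\]

\begin{lem}\label{l:beam}
On $\{|r-R|\leq1\}$, the function $U_+$ is microlocalized to the upward geodesics through $z_+$ which make an angle $O(e^{-R})$ with the axis. We can choose $\beta$ as in \eqref{e:b} so that $U_+-U_-\circ\tau^{-1}$ is negligible in $B(z_+,1/2)$.
\end{lem}

\begin{proof}
Write $\Phi_\sigma(d(x,o))$ as the average of the plane waves $e^{(1/2+i\sigma)\langle x,\vartheta\rangle}$ over $\vartheta\in\mathbb S^1$, and put $\xi=s(\cos\vartheta,\sin\vartheta)/\cosh R$. For $|r-R|\leq1$ we get
\[
U_+(z)=\lambda^2\int e^{i\lambda\Psi(z,\xi)}a(z,\xi;h)\,b(|\xi|\cosh R)\,d\xi,\qquad\Psi=\int_R^r\sqrt q+s\langle x,\vartheta\rangle .
\]
Here $q$ is bounded below, so $a$ is a classical symbol. Its principal part is positive at $z_+$. The phase solves the eikonal equation, and in an orthonormal frame
\[
\Psi(z_+,\xi)=0,\qquad d_z\Psi(z_+,\xi)=(\sqrt{1-|\xi|^2},\xi).
\]
So it parametrizes the geodesics through $z_+$ with these directions. This proves the first claim.

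In particular $U_+|_{\Pi_+}$ is negligible away from $z_+$. In normal coordinates $z'$ on $\Pi_+$ we have $\Psi=z'\cdot\xi+O(|z'|^2)$. Multiply $U_+|_{\Pi_+}$ by a radial cutoff and take the semiclassical Fourier transform in $z'$, with dual variable $\xi'$. The phase has a single nondegenerate critical point $(z',\xi)=(0,\xi')$, with critical value and signature zero. Since $|\partial^jb|\lesssim h^{-j/3}$, stationary phase applies. By rotation invariance the transform is, up to a positive constant,
\[
\sum_{j\geq0}h^jL_jb\quad\text{evaluated at }s=|\xi'|\cosh R .
\]
Here $L_j$ is a differential operator of order at most $2j$, and $L_0$ is a positive function. The formal inverse $\sum h^jL_j'$ has the same form. On $\mathcal J$ we have $\gamma^{-1}h^jL'_j\gamma=O(h^{j/6})$, and each derivative costs $h^{-1/4}$. Hence a Borel sum $\beta\sim\sum\gamma^{-1}h^jL_j'\gamma$ satisfies \eqref{e:b}. As $\gamma$ is negligible where $\chi_1\neq1$, the Fourier transform equals $\gamma$ up to a negligible, rapidly decaying error. It is real and even, so $U_+|_{\Pi_+}$ is real up to a negligible error.

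Now $U_-\circ\tau^{-1}=\overline{U_+\circ\iota}$ is microlocalized to the same upward geodesics as $U_+$. The difference of the two functions solves $Pu=0$ and vanishes on $\Pi_+$, both up to negligible errors. Factor $P$ microlocally into two operators of first order in the direction normal to $\Pi_+$. One factor is elliptic on upward covectors. Uniqueness for the Cauchy problem of the other factor shows that the difference is negligible.
\end{proof}

\section{Refocusing by a flat bundle}

Let $\Sigma'$ be the double of $A'\backslash\td V$. It covers $\Sigma$ with degree at most $\lambda$. Denote its halves by $V_1',V_2'$, and the fibre over $o$ by $\Ocal'\subset V_1'$. Performing the surgery of \S\ref{s:manifold} on $\RR\times\Sigma'$ at every point of $\Ocal'$ gives a cover $X'\to X$ of the same degree. In this section we prove the following.

\begin{prop}\label{p:quasi}
There are a flat unitary bundle $E'\to X'$ of rank at most $\lambda^6$ and a smooth section $u\neq0$, supported over a fixed compact subset of $X$, such that
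\[
\|Pu\|_{L^2}\lesssim\lambda^{O(1)-M/2}\|u\|_{L^2}.
\]
The bundle is obtained from a trivial one by cutting along finitely many disjoint two-sided surfaces and regluing by constant unitary matrices.
\end{prop}

\subsection{A kernel which is positive on each half}
For $z,z'\in I\times\HH^2$ define
\begin{gather*}
G_\pm(z,z')=\sum_{y\in\Ocal}f_\pm(z;y)\overline{f_\pm(z';y)},\qquad
G_0(z,z')=\frac1{|\Sigma|}\int_{\HH^2}f_\pm(z;y)\overline{f_\pm(z';y)}\,dy,\\
K=G_++G_--G_0 .
\end{gather*}
By \eqref{e:allpass}, $G_0$ does not depend on the sign. These kernels are Hermitian and invariant under the diagonal action of $\Gamma$.

The intersection $B(x,t)\cap B(x',t')$ lies in a ball of radius $(t+t'-d(x,x'))/2+C$. So its area and its number of points of $\Ocal$ are $O(e^{(t+t'-d(x,x'))/2})$. Summing \eqref{e:kernel} over integers $t,t'$ gives
\begin{equation}\label{e:Kbound}
|\nabla_z^kK(z,z')|\lesssim\lambda^{O(1)+k}e^{-d(x,x')/2},\qquad |P_zK(z,z')|=O(\lambda^{-\infty})e^{-d(x,x')/2}.
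\end{equation}

For $j=1,2$ choose a lift of $V_j'$ to $\HH^2$, with stabilizer $A_j'$ in $\pi_1(\Sigma')$. Then $Y_j=A_j'\backslash\HH^2$ is a surface with convex core $V_j'$. Let $\Omega_j$ be the product of $I$ with the $\delta$-neighbourhood of $V_j'$. We regard it as a subset of both $I\times Y_j$ and $I\times\Sigma'$. Its volume is $O(\lambda)$. Let $K_j$ be the self-adjoint operator on $L^2(\Omega_j)$ with kernel
\[
K_j(z,z')=\sum_{a\in A_j'}K(z,az').
\]
By \eqref{e:Kbound} and \eqref{e:poinc2},
\begin{equation}\label{e:Kj}
|\nabla_z^kK_j|\lesssim\lambda^{O(1)+k},\qquad P_zK_j=O(\lambda^{-\infty}).
\end{equation}

Let $\Omega_j^\pm=\Omega_j\cap\{\pm r\geq R-1\}$. There we have $|T(r)\mp T|\leq\delta/4$, since $R$ is large. So $U_\pm$ is negligible at distance more than $\delta/2$ from $o$. For $y\in\Ocal'$ let $U_{\pm,y}$ be the copy of $U_\pm$ centred at $y$ and smoothly cut off to $B(y,\delta)$. These functions have disjoint supports and vanish on $\Omega_2^\pm$.

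\begin{prop}\label{p:K}
The following hold up to errors of operator norm $\lesssim\lambda^{O(1)-M}$.
\begin{enumerate}
\item $K_j\geq0$.
\item The compression of $K_j$ to $L^2(\Omega_j^\pm)$ has kernel $\sum_{y\in\Ocal'}U_{\pm,y}(z)\overline{U_{\pm,y}(z')}$.
\item For each component $O$ of $\Omega_1\cap\Omega_2$, the compressions of $K_1$ and $K_2$ to $L^2(O)$ agree.
\end{enumerate}
\end{prop}

\begin{proof}
For (3), lift $O$ to the collar of a line with stabilizer $\langle c\rangle\subset\Gamma$, and use the two lifts of $V_1',V_2'$ adjacent to this line. The terms with $a\in\langle c\rangle\cap\pi_1(\Sigma')$ are common to $K_1$ and $K_2$. The other terms are controlled by \eqref{e:Kbound} and \eqref{e:girth}.

For (1) and (2) we drop the index $j$. Let $\Ocal_Y=A'\backslash\Ocal$. Functions of the Laplacian on $Y$ are obtained by summing their kernels on $\HH^2$ over $A'$; we denote them by the same symbols. For $g\in L^2(\Omega)$ put
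\[
J_\pm g(y)=\int_\Omega g(z)\overline{f_\pm(z;y)}\,dz,\qquad y\in Y .
\]
With $\Theta=\theta(\DD)$, \eqref{e:allpass} gives
\[
J_+g=\Theta J_-g,\qquad\|\Theta\|\leq1,\qquad\|J_+g\|_{L^2(Y)}=\|J_-g\|_{L^2(Y)}\lesssim\lambda^{O(1)}\|g\| .
\]
Unfolding the sums, we have
\begin{equation}\label{e:form}
\langle K_jg,g'\rangle=\sum_{\Ocal_Y}J_+g\,\overline{J_+g'}+\sum_{\Ocal_Y}J_-g\,\overline{J_-g'}-\frac1{|\Sigma|}\int_YJ_\pm g\,\overline{J_\pm g'} .
\end{equation}
Let $\varrho$ be the distance to the core of $Y$. Let $\omega$ be a cutoff in $\varrho$ with values in $[0,1]$, equal to $1$ for $\varrho\leq L$ and to $0$ for $\varrho\geq L+1$. Below $\|g\|,\|g'\|\leq1$.

\medskip\noindent\textbf{Step 1: Equidistribution far from the core.}

We claim that
\begin{equation}\label{e:far}
\Big|\sum_{\Ocal_Y}(1-\omega)J_\pm g\,\overline{J_\pm g'}-\frac1{|\Sigma|}\int_Y(1-\omega)J_\pm g\,\overline{J_\pm g'}\Big|\lesssim\lambda^{O(1)-M}.
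\end{equation}
Use Fermi coordinates $(\varrho,\vartheta)$ in a funnel of $Y$, and lift to $\HH^2$. Let $x$ be within distance $\delta$ of $\td V$, and let $y$ have $\varrho\geq1$. The geodesic from $x$ to $y$ passes through $\{|\varrho|\leq1\}$. Its inner product with the Killing field $\partial_\vartheta$ is constant, so the derivative of $d(x,y)$ in the $\vartheta$-coordinate of $y$ is at most $\cosh1$ in absolute value. Hence \eqref{e:kernel} and \eqref{e:poinc2} give
\[
|J_\pm g|+|\partial_\varrho J_\pm g|+|\partial_\vartheta J_\pm g|\lesssim\lambda^{O(1)}e^{-\varrho/2}.
\]
Take a partition of unity at unit scale in $(\varrho,\vartheta)$. The boundary of the core has length $O(\lambda)$, so there are $O(\lambda)$ pieces at each height $\varrho_0$. By Lemma~\ref{l:equi} each contributes an error $\lesssim\lambda^{O(1)}e^{-\kappa\varrho_0}$. Summing over $\varrho_0\geq L-2$ and using $e^{-\kappa L}=\lambda^{-M}$ proves \eqref{e:far}.

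\medskip\noindent\textbf{Step 2: Decay near the core.}

Consider a pulse with delay $|t|\geq T$. In \eqref{e:kernel} the distances $d\leq T/2$ contribute $O(\lambda^{-\infty})e^{-d/2}$. For $d\geq T/2$ we have $e^{-d/2}\leq e^{-T/8}e^{-d/4}$. By \eqref{e:poinc1} and \eqref{e:T}, the kernel of the pulse on $Y$ is therefore
\begin{equation}\label{e:near}
\lesssim\lambda^{O(1)}\big(e^{-T/8}+O(\lambda^{-\infty})\big)e^{L/2}\lesssim\lambda^{O(1)}e^{-3L}\qquad\text{on }\supp\omega\times\supp\omega .
\end{equation}
The area of $\supp\omega$ and its number of points of $\Ocal_Y$ are $O(\lambda e^L)$. In particular
\begin{equation}\label{e:theta}
\|\omega^{1/2}\Theta\,\omega^{1/2}\|\lesssim\lambda^{O(1)-M}.
\end{equation}

\medskip\noindent\textbf{Step 3: Positivity.}

Let $\psi=J_-g$. Take $g'=g$ in \eqref{e:form}. Both sums have nonnegative terms, so inserting $1-\omega$ can only decrease them. By \eqref{e:far},
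\[
\langle K_jg,g\rangle\geq\frac1{|\Sigma|}\Big(\|\psi\|^2-\|\omega^{1/2}\psi\|^2-\|\omega^{1/2}\Theta\psi\|^2\Big)-C\lambda^{O(1)-M}.
\]
Let $S\psi=(\omega^{1/2}\psi,\omega^{1/2}\Theta\psi)$. The diagonal blocks of $SS^*$ have norm at most $1$, and the off-diagonal blocks are controlled by \eqref{e:theta}. Thus $\|S\|^2\leq1+C\lambda^{O(1)-M}$, which proves (1).

\medskip\noindent\textbf{Step 4: The two ends.}

Suppose $g,g'$ are supported in $\Omega^+$. There $w_-$ has delay at least $T$, so \eqref{e:near} bounds $J_-g$ and $J_-g'$ on $\supp\omega$. Together with \eqref{e:far}, this shows that the last two terms of \eqref{e:form} cancel up to $\lambda^{O(1)-M}$. What remains is the periodization of $G_+$. On $\Omega^+$ we may cut off $f_+$ to distance $\delta$ from its centre. As in \eqref{e:Kbound}, this changes $G_+$ by $O(\lambda^{-\infty})e^{-d(x,x')/2}$. After the cutoff only the points of $\Ocal'$ contribute, which proves (2) on $\Omega^+$. The argument on $\Omega^-$ is symmetric.
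\end{proof}

\subsection{Construction of the quasimode}
The \emph{Gram operator} of $F\in L^2(O;\CC^D)$ is the operator on $L^2(O)$ with kernel $\sum_iF_i(z)\overline{F_i(z')}$.

\begin{lem}\label{l:gram}
If $F,F'\in L^2(O;\CC^D)$ have Gram operators $B,B'$, then there is a unitary matrix $W$ with
\[
\|F-WF'\|_{L^2}^2\leq2D\,\|B-B'\| .
\]
\end{lem}

\begin{proof}
View $F,F'$ as maps $\CC^D\to L^2(O)$, so that $B=FF^*$ and $B'=F'F'^*$. Write $\|\cdot\|_1$ for the trace norm. The minimum of the left side over $W$ is $\tr B+\tr B'-2\|F^*F'\|_1$. By polar decomposition,
\[
\|F^*F'\|_1=\|B^{1/2}B'^{1/2}\|_1\geq\tr(B^{1/2}B'^{1/2}).
\]
So the minimum is at most $\|B^{1/2}-B'^{1/2}\|_{\rm HS}^2$. By the Powers--St\o rmer inequality \cite{PS} this is at most $\|B-B'\|_1$. Finally, $B-B'$ has rank at most $2D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:quasi}]
In this proof \emph{small} means $\lesssim\lambda^{O(1)-M/2}$. We use repeatedly the interior estimate
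\[
\|\nabla v\|_{L^2}\lesssim\lambda\|v\|_{L^2}+\|Pv\|_{L^2},
\]
where the norms on the right are taken over a slightly larger set.

\medskip\noindent\textbf{Step 1: Factor the kernels.}

Divide $\Omega_j$ into $O(\lambda^5)$ cells of diameter $\lambda^{-4/3}$. On each cell replace $K_j(\cdot,z')$ by its Taylor polynomial of degree less than $k$. By \eqref{e:Kj} we get an operator of rank $O(\lambda^5)$ within $C_k\lambda^{O(1)-k/3}$ of $K_j$. Taking $k$ large, we see that at most $D=\lfloor\lambda^6\rfloor$ eigenvalues $\nu_i$ of $K_j$ exceed $\lambda^{-M}$. Let $e_i$ be corresponding orthonormal eigenfunctions, and define
\[
F_j=(\nu_i^{1/2}e_i)_i:\Omega_j\to\CC^D,
\]
padded with zeros. Since $e_i=\nu_i^{-1}K_je_i$, the function $F_j$ is smooth, and $PF_j=O(\lambda^{-\infty})$ by \eqref{e:Kj}. By Proposition~\ref{p:K}(1), its Gram operator differs from $K_j$ by $\lesssim\lambda^{O(1)-M}$.

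\medskip\noindent\textbf{Step 2: Glue the two halves.}

The set $\Omega_1\cap\Omega_2$ has $O(\lambda)$ components $O$, one for each boundary circle of $V_1'$. Proposition~\ref{p:K}(3) and Lemma~\ref{l:gram} give unitary matrices $W_O$ such that $F_1-W_OF_2$ is small in $L^2(O)$. There are no triple overlaps, so the $W_O$ are the transition matrices of a flat unitary bundle over $\RR\times\Sigma'$. Let $\rho_1+\rho_2=1$ be a partition of unity on $\Sigma$ subordinate to the $\delta$-neighbourhoods of $V_1,V_2$. Define the section
\[
F=\rho_1F_1+\rho_2F_2 .
\]
On $O$ we have $PF=[P,\rho_1](F_1-W_OF_2)+O(\lambda^{-\infty})$. Hence $PF$ is small in $L^2(\{|r|\leq R+3/4\})$.

Next apply Proposition~\ref{p:K}(2) and Lemma~\ref{l:gram}. We find that $F_2$ is small on $\Omega_2^\pm$, and that there are unit vectors $v_{\pm,y}\in\CC^D$ for which
\begin{equation}\label{e:ends}
F-\sum_{y\in\Ocal'}U_{\pm,y}\,v_{\pm,y}
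\end{equation}
is small in $L^2(\{R-1\leq\pm r\leq R+1\})$. It is then small in $H^1(\{R-1/2\leq\pm r\leq R+2/3\})$.

\medskip\noindent\textbf{Step 3: Close the handles.}

Across the handle at $y\in\Ocal'$, glue the bundle by a unitary matrix taking $v_{-,y}$ to $v_{+,y}$. This defines $E'\to X'$, and it has the form stated in the proposition.

Let $n$ be the signed distance to the nearest lift of $\Pi_\pm$, positive in the half-spaces. Choose a smooth $\psi$ with $\psi(n)=1$ for $n\leq-1/10$ and $\psi(n)+\psi(-n)=1$. Choose $\chi_0(r)$ equal to $1$ for $|r|\leq R+1/2$ and supported in $|r|\leq R+2/3$. The set $\{n<1/5\}$ maps to $X'$ by a local isometry which respects the bundles. Let $u$ be the push-forward of $\chi_0\psi(n)F$, that is, its sum over preimages.

Up to a small error, $Pu$ is the push-forward of $[P,\chi_0\psi(n)]F$. By \eqref{e:ends} we may replace $F$ here by $\sum_yU_{\pm,y}v_{\pm,y}$. By the first part of Lemma~\ref{l:beam}, $U_\pm$ is negligible on $\supp\psi(n)\cap\{\pm r\geq R+1/2\}$. For the same reason, $[P,\psi(n)]U_\pm$ is negligible outside $B(z_\pm,1/4)$. The map $\tau$ reverses the sign of $n$. So the two contributions at the handle $y$ add up to
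\[
\Big([P,\psi(n)]U_++[P,\psi(-n)](U_-\circ\tau^{-1})\Big)v_{+,y}.
\]
This is negligible by the second part of Lemma~\ref{l:beam}, because $\psi(n)+\psi(-n)=1$. Hence $Pu$ is small.

Finally $u=F$ on $\{R-1\leq r\leq R-1/2\}$. There the Plancherel formula gives $\|U_+(r,\cdot)\|_{L^2}^2\gtrsim\lambda^{2}h^{1/3}$. By \eqref{e:ends} we get $\|u\|_{L^2}\geq1$, provided $M$ exceeds an absolute constant.
\end{proof}

\section{Proof of the main Theorem}\label{s:proof}

The exponent $O(1)$ in Proposition~\ref{p:quasi} is absolute. We can therefore choose $M$ so that, for large $\lambda$,
\begin{equation}\label{e:quasi}
\|Pu\|_{L^2}\leq\lambda^{-N-12}\|u\|_{L^2}.
\end{equation}
Let $E$ be the direct image of $E'$ on $X$. It is a flat unitary bundle of rank at most $\lambda^7$, and $u$ is a section of it satisfying \eqref{e:quasi}. Fix $\chi\in C_c^\infty(X;[0,1])$ equal to $1$ on a sufficiently large compact set. The identity $R_E(\zeta)(\Delta_E-1-\zeta^2)u=u$ holds for all $\zeta$ by continuation. Thus either $\lambda$ is a resonance, or
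\begin{equation}\label{e:lower}
\|\chi R_E(\lambda)\chi\|\geq\lambda^{N+12}.
\end{equation}

\subsection{Resonances}
Part (1) follows from \eqref{e:lower} and the next proposition with $w=\lambda^{-N}$, since its bound is then $O(\lambda^{N+11}\log\lambda)$. The proof is the argument of \cite{TZ,St}, with the dependence on the rank made explicit.

\begin{prop}
Let $E$ be any flat unitary bundle over $X$ of rank $D$, and let $0<w\leq1/16$. If $E$ has no resonance in $\{|\zeta-\lambda|\leq w\}$, then
\[
\|\chi R_E(\lambda)\chi\|\leq CD\lambda^4w^{-1}\log(1/w),
\]
where $C$ is independent of $E$, $w$ and the large parameter $\lambda$.
\end{prop}

\begin{proof}
We use Vasy's method \cite{Vas} in the form of \cite[Theorems 5.30, 5.33, 5.34]{DZ}; see also \cite[\S2.2]{Tao}. For $|\Re\zeta-\lambda|\leq1/2$ and $|\Im\zeta|\leq1/3$, it provides a holomorphic Fredholm family $\Pcal(\zeta)$ on a compact manifold which extends $X$ by a collar. It also provides an operator $Q\in\Psi_h^{\rm comp}(X)$, for which we may assume $Q=\chi Q\chi$. They have the following properties.
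\begin{itemize}
\item $R_Q(\zeta)=(\Pcal(\zeta)-iQ)^{-1}$ exists and is $O(\lambda)$ on $L^2$.
\item $\chi R_E(\zeta)\chi$ equals $h^2\chi\Pcal(\zeta)^{-1}\chi$, multiplied on both sides by functions whose moduli are bounded above and below on $\supp\chi$.
\end{itemize}
These results are stated for the trivial bundle. Their proof combines elliptic, propagation, radial and energy estimates. The estimates use only the calculus and the sharp G\aa rding inequality for scalar operators, whose kernels can be taken supported near the diagonal. Such operators act componentwise in local flat unitary frames. So the results hold for every $E$, with constants independent of $E$.

The trace norm of $Q$ on sections of $E$ is $O(D\lambda^3)$. Put $\mathcal T(\zeta)=i\chi R_Q(\zeta)Q$ and $B=D\lambda^4$, so that $\|\mathcal T\|_1\lesssim B$. The resolvent identity gives
\[
\chi\Pcal^{-1}\chi=(1+\mathcal T)^{-1}\chi R_Q\chi,\qquad(1+\mathcal T)^{-1}=1-i\chi\Pcal^{-1}Q .
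\]
By self-adjointness,
\begin{equation}\label{e:sa}
\|R_E(\zeta)\|\leq(2\Re\zeta\,\Im\zeta)^{-1}\qquad\text{for }\Re\zeta>0,\ \Im\zeta>0 .
\end{equation}
At $\zeta_1=\lambda+i/16$ this gives $\|\chi\Pcal^{-1}Q\|_1\lesssim B$. Hence $\log|\det(1+\mathcal T)|$ is at least $-CB$ at $\zeta_1$, and at most $CB$ on the disc $|\zeta-\zeta_1|\leq1/4$. By Cartan's minimum modulus estimate \cite[Chapter I, Theorem 11]{Le}, there is $w'\in[w/2,w]$ such that
\[
\log|\det(1+\mathcal T(\zeta))|\geq-CB\log(1/w)\quad\text{for }|\zeta-\lambda|=w' .
\]
We also have $\|(1+\mathcal T)^{-1}\|\leq e^{\|\mathcal T\|_1}/|\det(1+\mathcal T)|$. So on this circle
\[
\log\|\chi R_E(\zeta)\chi\|\leq\Lambda:=CB\log(1/w).
\]

Put $t=w/\Lambda$, and consider the region $\{|\zeta-\lambda|<w',\ \Im\zeta<t\}$. It contains no resonance, so $\log\|\chi R_E\chi\|$ is subharmonic there. This function is at most $\log(1/t)$ on the straight part of the boundary, by \eqref{e:sa}. It is at most $\Lambda$ on the circular part, whose harmonic measure seen from $\lambda$ is $O(t/w)$. Therefore
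\[
\log\|\chi R_E(\lambda)\chi\|\leq\log(1/t)+O(\Lambda t/w)=\log(\Lambda/w)+O(1).\qedhere
\]
\end{proof}

\subsection{Finite covers}
We now prove part (2). The bundle $E'$, of rank $D$, is defined by unitary matrices $W_e$ attached to disjoint two-sided surfaces $S_e\subset X'$. No relations among the $W_e$ are required, so we may replace them by arbitrary permutations to obtain a cover.

Let $\epsilon>0$. Divide the unit sphere of $\CC^D$ into $n$ sets $C_i$ of equal measure and diameter at most $\epsilon$, and pick $\xi_i\in C_i$. By Hall's marriage theorem there are permutations $\pi_e$ with $W_eC_i\cap C_{\pi_e(i)}\neq\varnothing$ for all $i$. Then
\begin{equation}\label{e:perm}
|W_e\xi_i-\xi_{\pi_e(i)}|\leq2\epsilon .
\end{equation}
Cut $n$ copies of $X'$ along the $S_e$ and reglue them by the $\pi_e$. This gives a finite cover $X''$, possibly disconnected.

Write $u=\sum_\alpha u_\alpha$ as a finite sum of sections supported in small balls, each meeting at most one $S_e$. Express $u_\alpha$ in the trivialization coming from one side of that surface. On the lift of the ball which lies in the $i$-th sheet on that side, take the scalar function $\langle u_\alpha,\xi_i\rangle$. Let $u''$ be the sum of all these functions. By \eqref{e:perm}, on the $i$-th sheet $u''$ is within $O(\epsilon)$ of $\langle u,\xi_i\rangle$ in $C^2$. Here $\lambda$ and $u$ are fixed, and the constant may depend on them. For $v\in\CC^D$ we have
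\[
\frac1n\sum_i|\langle v,\xi_i\rangle|^2=\Big(\frac1D+O(\epsilon)\Big)|v|^2 .
\]
It follows that $\|Pu''\|/\|u''\|\to\|Pu\|/\|u\|$ as $\epsilon\to0$. By \eqref{e:quasi}, for small $\epsilon$ some component of $X''$ carries a nonzero function $u''$ with $\|Pu''\|\leq\lambda^{-N}\|u''\|$, supported where $\chi=1$. Since $u''=R_{X''}(\lambda)Pu''$, this proves (2) and completes the proof of the Theorem.\qed

\end{document}
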